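\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheoremstyle{bold}{10pt}{10pt}{\normalfont}{}{\bfseries}{:}{.5em}{}
\theoremstyle{bold}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\MT}{\operatorname{\sf MT}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\et}{\text{\rm\'et}}
\newcommand{\cris}{\mathrm{cris}}
\newcommand{\dR}{\mathrm{dR}}
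\newcommand{\rig}{\mathrm{rig}}
\newcommand{\pf}{\noindent{\bf Proof:}\ }
\newcommand{\pfstep}{\noindent{\bf Proof. Step 1:}\ }
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1:}\ }
\newcommand{\done}{\ \rule{5pt}{5pt}\medskip}

\begin{document}

\begin{center}
{\LARGE\bf Monodromy invariant Hodge classes\\[1mm]
and the Mumford--Tate conjecture\\[2mm] for generic fibres}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

{\small\hspace{0.03\linewidth}
\begin{minipage}[t]{0.9\linewidth}
{\bf Abstract}\\
{\bf The fixed part} of a smooth projective family is the space of
cohomology classes invariant under the monodromy. We prove that the
fixed part in degree $2m$ has Hodge type $(m,m)$ if and only if it
consists of Tate classes. This implies the Mumford--Tate conjecture,
for all primes, for the very general fibre of any family whose
connected monodromy group is equal to its Hodge group. The degree and
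the geometry of the fibres are arbitrary, and the Hodge classes are not
assumed to be absolute. The result applies to every family which has a
degeneration of Hodge--Tate type. We also show that the Hodge and Tate
conjectures in codimension two are equivalent for a very general
non-rigid Calabi--Yau fourfold.
\end{minipage}}

\tableofcontents

\bigskip

Everywhere below, $k\subset\C$ is a finitely generated field, $\Gal_k$
is its absolute Galois group, and $S$ is a smooth, geometrically
connected variety over $k$. ``A family'' is a smooth projective
morphism of constant relative dimension.

\section{The Mumford--Tate group and the monodromy group}
\label{_MT_Section_}

Let $X$ be a smooth projective variety over a finitely generated field
$L\subset\C$, and $V=H^i(X(\C),\Q)$. {\bf The Mumford--Tate group}
$\MT\subset\GL(V)$ is the smallest $\Q$-subgroup whose complexification
contains the cocharacter acting as $z^p$ on $V^{p,q}$. Denote by
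$G_\ell$ the identity component of the Zariski closure of the image of
$\Gal_L$ in $\GL(V\otimes\Q_\ell)$. {\bf The Mumford--Tate conjecture}
states that $G_\ell=\MT_{\Q_\ell}$; see \cite{Moonen2} for a survey.
A vector fixed by an open subgroup of $\Gal_L$ is called {\bf a Tate
class}. Thus the inclusion $G_\ell\subset\MT_{\Q_\ell}$ says that all
rational tensors of type $(0,0)$ are Tate classes.

Even this inclusion is open. Deligne \cite{DeligneAH} proved it for
abelian varieties by showing that their Hodge classes are absolute. Much
of the later work reduces to this case by using the monodromy of a
family, as in the theorems of Andr\'e \cite{Andre2} and Moonen
\cite{Moonen1} on the second cohomology of varieties with $h^{2,0}=1$.
For general families, Kreutz \cite{Kreutz} proved, under a monodromy
condition, that the special subvarieties defined by Hodge classes and by
Tate classes coincide. As he points out, his method does not compare the
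two groups. Recently Tang--Zou \cite{TZ} and Ito--Zou \cite{IZ} proved
the conjecture in all degrees for hyperk\"ahler varieties, whose Hodge
classes are not known to be absolute. Their proof depends on the
Looijenga--Lunts--Verbitsky algebra, which is specific to these varieties.

For the generic fibre of a family, the monodromy gives a lower bound for
$G_\ell$. The difficulty is the upper bound. It is immediate when all
invariant tensors come from the polarization. In general they do not:
as soon as an irreducible local system occurs with multiplicity $r>1$,
the Galois group could act on the multiplicity space through a large
subgroup of $\GL_r$. We show that this does not happen when the Hodge
structure on the invariant tensors is trivial.

\begin{definition}
{\bf A geometric system} on $S$ is a finite direct sum of expressions
\begin{equation}\label{_summand_Equation_}
R^{i_1}f_{1*}\Q\otimes\dots\otimes R^{i_r}f_{r*}\Q\,(m),
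\end{equation}
where $f_j:X_j\to S$ are families. The weight of this summand is
$\sum i_j-2m$.
\end{definition}

A geometric system $H$ gives a sum of polarizable variations of Hodge
structure on $S(\C)$, and a lisse $\Q_\ell$-sheaf on $S$ for each $\ell$.
Tensor products and duals of geometric systems are geometric, the latter
by Poincar\'e duality.

For $s\in S(\C)$, let $\MT_s$ and $G_{\ell,s}$ be the two groups attached
to the fibre $H_s$ over the field $k(s)\subset\C$. Let
$w:\Gm\to\GL(H_s)$ be the grading by weight. {\bf The connected monodromy
group} $M_s$ is the identity component of the Zariski closure of the
image of $\pi_1(S(\C),s)$. Replacing $k$ by a finite extension and $S$ by
a finite \'etale cover changes none of these groups. After such a
replacement the Zariski closure of the monodromy is $M_s$ itself; we then
say that the monodromy is connected.

We use three classical facts.
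\begin{description}
\item[(a)] The space of monodromy invariants is a Hodge substructure of
$H_s$, and its Hodge structure does not depend on $s$ (the theorem of the
fixed part, \cite[4.1.2]{DeligneH}).
\item[(b)] The group $M_s$ is semisimple (\cite[4.2.9]{DeligneH}).
\item[(c)] Outside of a countable union of proper analytic subsets, the
groups $\MT_s$ are preserved by parallel transport, and $M_s$ is a normal
subgroup of $\MT_s$ (\cite[Lemma 4, Theorem 1]{Andre1}). These points are
called {\bf Hodge generic}.
\end{description}
We call $s$ {\bf very general} if it is Hodge generic and lies over the
generic point of $S$. This excludes countably many more subvarieties.
A very general fibre is the generic fibre over $k(S)$, with a very
general embedding of $k(S)$ into $\C$.

\begin{definition}
A geometric system has {\bf full monodromy} if $\MT_s=w(\Gm)\cdot M_s$
for Hodge generic $s$. Equivalently, $M_s$ is the Hodge group (the
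special Mumford--Tate group) of $H_s$.
\end{definition}

\begin{claim}\label{_full_Claim_}
The monodromy of $H$ is full if and only if all $M_s$-invariant tensors of
weight $0$ in the spaces $H_s^{\otimes a}\otimes(H_s^*)^{\otimes b}$ have
type $(0,0)$. In this case, $\MT_s\subset w(\Gm)\cdot M_s$ for every
$s\in S(\C)$.
\end{claim}

\pf
The group $w(\Gm)\cdot M_s$ is reductive by (b). Therefore it is the
stabilizer of its invariant tensors (\cite[Proposition 3.1]{DeligneAH}),
which are the $M_s$-invariant tensors of weight $0$. It contains $\MT_s$
precisely when these tensors have type $(0,0)$. By (a), applied on a cover
with connected monodromy, this condition is independent of $s$. At a Hodge
generic point the opposite inclusion holds by (c).
\done

The main result is the following.

\begin{theorem}\label{_main_Theorem_}
Let $H$ be a geometric system with full monodromy, and $\ell$ any prime.
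Then
\begin{description}
\item[(i)] $G_{\ell,s}\subset(w(\Gm)\cdot M_s)_{\Q_\ell}$ for all
$s\in S(\C)$. In particular, $G_{\ell,s}\subset(\MT_s)_{\Q_\ell}$ at every
Hodge generic point.
\item[(ii)] If $s$ is very general, then $G_{\ell,s}=(\MT_s)_{\Q_\ell}$.
\end{description}
\end{theorem}

\pfstep
We may assume that the monodromy is connected. The group
$G:=w(\Gm)\cdot M_s$ is the stabilizer of finitely many tensors. Each of
them lies in the fixed part of a geometric system of weight $0$, namely
the weight $0$ part of some $H^{\otimes a}\otimes(H^*)^{\otimes b}$. This
fixed part has type $(0,0)$ by Claim \ref{_full_Claim_}. By Theorem
\ref{_fixed_Theorem_} below, $\pi_1^\et(S,s)$ acts on it through a finite
group. The action of $\Gal_{k(s)}$ factors through $\pi_1^\et(S,s)$, hence
the connected group $G_{\ell,s}$ fixes all these tensors. This proves (i).

\step{2}
If $s$ is very general, the map $\Gal_{k(s)}\to\pi_1^\et(S,s)$ is
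surjective, because $S$ is normal. Therefore
\[
(M_s)_{\Q_\ell}\subset G_{\ell,s}\subset G_{\Q_\ell}.
\]
If $w$ is trivial, we are done. Otherwise $G$ is connected of dimension
$\dim M_s+1$. Take a non-zero graded piece of $H$ of weight $n\neq0$ and
rank $r$. Its determinant is trivial on the semisimple group $M_s$. Spread
the families out over a scheme of finite type over $\Z[1/\ell]$. By the
Weil conjectures \cite{DeligneW}, the value of this determinant at the
Frobenius of a point with residue field $\F_q$ has absolute value
$q^{nr/2}$. Thus the determinant has infinite order on the Galois group,
and is non-trivial on $G_{\ell,s}$. This gives $G_{\ell,s}=G_{\Q_\ell}$.
\done

\begin{remark}
Part (i) applies, in particular, to Hodge generic points defined over
number fields. For the existence of such points, see \cite{BBU}.
\end{remark}

Under a weaker assumption, familiar from the rigidity theorem of Faltings
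\cite{FaltingsA}, we obtain the conjecture up to the centre.

\begin{theorem}\label{_rigid_Theorem_}
Let $H$ be a geometric system of pure weight, and $s$ a very general
point. Assume that the algebra $D=\End_{M_s}(H_s)$ has type $(0,0)$. Then
$G_{\ell,s}$ is reductive for all $\ell$, so that the Galois representation
$H_s\otimes\Q_\ell$ is semisimple. Moreover, $G_{\ell,s}$ and
$(\MT_s)_{\Q_\ell}$ have the same derived group and the same commutant.
\end{theorem}

\pf
Assume that the monodromy is connected. Then $D$ is the fixed part of
$H\otimes H^*$. It is a semisimple algebra; denote its centre by $Z$.
Let $A$ be either $G_{\ell,s}$ or $(\MT_s)_{\Q_\ell}$. Both groups contain
$(M_s)_{\Q_\ell}$ as a normal subgroup. Both commute with $D$: the first
by Theorem \ref{_fixed_Theorem_}, and the second by assumption.

A connected group acts on a semisimple normal subgroup by inner
automorphisms. Hence, over $\overline\Q_\ell$, each element of $A$ can be
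written as $gd$, with $g\in M_s$ and $d\in D^\times$. Since $gd$ and $g$
commute with $D$, we have $d\in Z^\times$. We obtain
$M_s\subset A\subset M_s\cdot Z^\times$, where $Z^\times$ is a torus
commuting with $M_s$. Therefore $A$ is reductive, its derived group is
$(M_s)_{\Q_\ell}$, and its commutant is $D\otimes\Q_\ell$.
\done

\section{The Galois action on the fixed part}
\label{_fixed_Section_}

Let $H$ be a geometric system, and $I=H^0(S(\C),H)$ its fixed part. The
space $I_\ell:=I\otimes\Q_\ell$ consists of the invariants of the geometric
\'etale fundamental group. Therefore $\pi_1^\et(S,s)$ acts on $I_\ell$
through its quotient $\Gal_k$. If this action has finite image, the
elements of $I$ are Tate classes on every fibre.

\begin{theorem}\label{_fixed_Theorem_}
Let $H$ be a geometric system of weight $0$, and $I$ its fixed part. Then
the following are equivalent.
\begin{description}
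\item[(i)] The Hodge structure $I$ has type $(0,0)$.
\item[(ii)] There exists a finite extension $k'/k$ such that $\Gal_{k'}$
acts trivially on $I_\ell$ for all $\ell$.
\item[(iii)] For some $\ell$, the image of $\Gal_k$ in $\GL(I_\ell)$ is
finite.
\end{description}
\end{theorem}

The idea of combining crystalline slopes with Kronecker's theorem
(Step 3) is taken from Kisin and Wortmann \cite{KW}, who worked with motives
under the Tate and semisimplicity conjectures. The fixed part is not known
to be cut out by an algebraic correspondence, and Lemma
\ref{_compatible_Lemma_} serves as a substitute. The argument excluding a
unipotent group in Step 4 is that of Ito and Zou \cite[Section 2.1]{IZ}.

\medskip

\pfstep
Clearly, (ii) implies (iii). We reduce the implications
(i)$\Rightarrow$(ii) and (iii)$\Rightarrow$(i) to the case when $k$ is a
number field.

Write $k=k_0(T)$, where $k_0$ is a number field and $T$ is smooth and
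geometrically connected over $k_0$. After shrinking $T$, the variety $S$
is the generic fibre of a smooth morphism $\mathcal S\to T$ which admits a
relative normal crossing compactification, and $H$ extends to
$\mathcal S$. Then $\mathcal S(\C)\to T(\C)$ is a locally trivial
fibration, and $S(\C)$ is its fibre over the point given by $k\subset\C$.
The fixed parts along the fibres form a local subsystem of $H$ on
$\mathcal S(\C)$, with fibre $I$. By (a), it is a subvariation of Hodge
structure.

The group $\pi_1(\mathcal S(\C))$ acts on $I$ through a finite group in
both cases. In case (i), it preserves a lattice and a definite
polarization. In case (iii), this follows from the surjectivity of
$\pi_1^\et(S)\to\pi_1^\et(\mathcal S)$.

Let $\mathcal S'$ be the finite cover corresponding to the kernel of this
action. It is defined over a number field $k_0'$. The kernel contains the
image of $\pi_1(S(\C))$, hence the fixed part of $H$ on $\mathcal S'$ is
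exactly $I$. The group $\pi_1^\et(\mathcal S')$ is open in the quotient
$\pi_1^\et(\mathcal S)$ of $\pi_1^\et(S)$, and acts on $I_\ell$ through
$\Gal_{k_0'}$. Therefore each of the three conditions holds for $S/k$ if
and only if it holds for $\mathcal S'/k_0'$.

\step{2}
From now on, $k$ is a number field, which we are free to enlarge. We may
assume that $H$ is a single summand \eqref{_summand_Equation_}, with
$\sum i_j=2m$. We may also replace $S$ by a smooth affine curve $C\to S$
such that $\pi_1(C(\C))$ surjects onto $\pi_1(S(\C))$. By the Lefschetz
theorem, a general linear curve section of an affine open subset has this
property. (When $S$ is a point, take $C=\mathbb A^1$.) Fix $s\in C(k)$.

Let $g:Y\to C$ be the fibre product of the families $f_j$, and
$\overline Y$ a smooth projective compactification of $Y$ over $k$.
Restriction to $Y_s$, followed by the K\"unneth projection, gives a map
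\begin{equation}\label{_rho_Equation_}
\rho:\ H^{2m}(\overline Y)(m)\longrightarrow H^{2m}(Y_s)(m)
\longrightarrow\Big(\bigotimes_jH^{i_j}(X_{j,s})\Big)(m).
\end{equation}
It is defined in Betti, \'etale and de Rham cohomology, and in crystalline
cohomology at places of good reduction. It commutes with the comparison
isomorphisms, because they respect pullbacks and cup products.

By \cite[4.1.1]{DeligneH}, the image of the first arrow in Betti cohomology
is the space of all monodromy invariants. The second arrow is a projection
onto a direct summand of the local system. Therefore $\im\rho_B=I$ and
$\im\rho_\ell=I_\ell$. Let $I_\dR=\im\rho_\dR$, with the filtration induced
from the target. Then $I_\dR\otimes_k\C=I\otimes\C$ as filtered spaces.

The comparison theorems of $p$-adic Hodge theory (\cite{FaltingsC,Tsuji})
show that $I_p$ is de Rham at each place $v\mid p$, and crystalline if
$\overline Y$ and the $X_{j,s}$ have good reduction at $v$. Fontaine's
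functors are exact and strict on such representations. This gives
\begin{equation}\label{_Fontaine_Equation_}
D_\dR(I_p)=I_\dR\otimes_kk_v,\qquad D_\cris(I_p)=\im\rho_\cris,
\end{equation}
the second equality holding at places of good reduction. In particular,
(i) holds if and only if all Hodge--Tate weights of $I_p$ at $v$ vanish,
for any given $p$ and $v\mid p$. A representation with finite image has
this property. We have proved that (iii) implies (i).

\step{3}
Assume (i). Let $\Sigma$ be the finite set of places given by Lemma
\ref{_compatible_Lemma_} below. For $v\notin\Sigma$, with residue field
$\F_q$ of characteristic $p$, the lemma gives a monic polynomial
$P_v\in\Q[t]$ which is the characteristic polynomial of Frobenius both on
$D_\cris(I_p)$ and on $I_\ell$, for all $\ell\neq p$. We claim that its
roots are roots of unity.

The filtered module $D_\cris(I_p)$ is weakly admissible, and the only jump
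of its filtration is $0$. Therefore its slopes are non-negative and their
sum is $0$, so all of them vanish. Thus all roots of $P_v$ in
$\overline\Q_p$ are units, and $P_v\in\Z_{(p)}[t]$.

On the other hand, $I_\ell\subset H^{2m}(Y_{s,\overline k},\Q_\ell)(m)$.
By the Weil conjectures, every root of $P_v$ has the form $q^{-m}\beta$,
where $\beta$ is an algebraic integer with all complex absolute values equal
to $q^m$. Therefore $P_v\in\Z[1/p][t]$, and its complex roots lie on the
unit circle. We obtain $P_v\in\Z[t]$, and the claim follows from
Kronecker's theorem.

\step{4}
We prove that the image of $\Gal_k$ in $\GL(I_\ell)$ is finite for each
$\ell$. Let $d=\dim I$. Choose $N$ such that $\zeta^N=1$ for all roots of
unity $\zeta$ of degree at most $d$ over $\Q$. By Step 3, the identity
$(\gamma^N-1)^d=0$ holds on $I_\ell$ for the Frobenius elements at almost
all places. By Chebotarev's theorem, it holds on the Zariski closure of the
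image of $\Gal_k$. The identity component $U$ of this closure contains no
non-trivial torus, hence it is unipotent.

Suppose that $U\neq1$. Over a finite extension $k_1/k$ the Zariski closure
is equal to $U$. A surjection $U\to\mathbb G_a$ then gives a non-zero
continuous homomorphism $\Gal_{k_1}\to\Q_\ell$, that is, a
$\Z_\ell$-extension of $k_1$. Any $\Z_\ell$-extension is unramified outside
of $\ell$. At the places dividing $\ell$, the Hodge--Tate weights of
$I_\ell$ vanish by Step 2. By Sen's theorem \cite[Corollary 1]{Sen}, the
inertia groups at these places have finite image in $\GL(I_\ell)$, hence
trivial image in $\Q_\ell$. We have obtained an infinite, everywhere
unramified abelian extension of a number field. This contradicts the
finiteness of the class group.

\step{5}
For two primes $\ell,\ell'$, the representations $I_\ell$ and $I_{\ell'}$
factor through a common finite Galois group. Each element of this group is
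a Frobenius element at some $v\notin\Sigma$ not dividing $\ell\ell'$, so it
has the same characteristic polynomial on both spaces. An operator of finite
order is trivial if and only if its characteristic polynomial is $(t-1)^d$.
Therefore the kernel of the action is independent of $\ell$, which gives (ii).
\done

\begin{lemma}\label{_compatible_Lemma_}
In the situation of Step 2, with no assumption on the Hodge type of $I$,
there exists a finite set $\Sigma$ of places of $k$ with the following
property. Let $v\notin\Sigma$ be a finite place with residue field $\F_q$,
$q=p^a$. Then $I_p$ is crystalline at $v$, and $I_\ell$ is unramified at $v$
for all $\ell\neq p$. The characteristic polynomial of the geometric
Frobenius on $I_\ell$ has rational coefficients, and is equal to that of
$\varphi^a$ on $D_\cris(I_p)$.
\end{lemma}

\pfstep
Choose $\Sigma$, containing the places ramified over $\Q$, such that the
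families $f_j$, the point $s$ and the embedding $Y\subset\overline Y$ extend
over the ring of $\Sigma$-integers, with $f_j$ and $\overline Y$ smooth and
projective. We also require the model of $C$ to be the complement of a
non-empty \'etale divisor in a smooth projective curve with geometrically
connected fibres. This choice does not involve $\ell$. The assertions about
ramification follow from \eqref{_rho_Equation_}. We denote the reductions by
a subscript $v$.

Let $\mathcal E_\ell$ be the lisse sheaf on $C_v$ given by
\eqref{_summand_Equation_}. It extends to the model of $C$ over
$\mathcal O_v$. Since the generic fibre has characteristic $0$, this
extension is tamely ramified along the boundary, by Abhyankar's lemma. By
the specialization theorem for the tame fundamental group
(\cite[XIII]{SGA1}), the geometric monodromy groups on the generic and the
special fibre coincide. This gives a Frobenius equivariant isomorphism
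\begin{equation}\label{_specialization_Equation_}
I_\ell=H^0(C_v\otimes\overline\F_q,\mathcal E_\ell).
\end{equation}

\step{2}
The relative crystalline cohomology of a smooth projective morphism to
$C_v$ is a convergent $F$-isocrystal, whose fibres at closed points are the
rational crystalline cohomology groups of the fibres (\cite{Ogus}). This
$F$-isocrystal is overconvergent (\cite{MatsudaTrihan}; see also
\cite{Lazda}). Thus \eqref{_summand_Equation_} defines an overconvergent
$F$-isocrystal $\mathcal E_p$ on $C_v$, with coefficients in $k_v$.

By the theorem of Katz and Messing \cite{KM}, the characteristic polynomial
of Frobenius at a closed point of $C_v$ is the same for $\mathcal E_p$ and
$\mathcal E_\ell$. It has rational coefficients, and its complex roots have
absolute value $1$. Therefore the duals $\mathcal E_p^*$ and
$\mathcal E_\ell^*$ are pure of weight $0$ and have the same $L$-function
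$L(t)\in\Q[[t]]$.

\step{3}
We recover $H^0$ from the poles of $L(t)$. This argument is standard;
compare \cite{DAddezio}. Let $\mathcal E$ be $\mathcal E_\ell$ or
$\mathcal E_p$, and use the geometric \'etale or the rigid cohomology of
$C_v$, respectively. Since $C_v$ is affine, $H^0_c(\mathcal E^*)=0$. The
trace formula of Grothendieck, and its $p$-adic version \cite{ELS}, give
\begin{equation}\label{_L_Equation_}
L(t)=\frac{\det(1-tF\mid H^1_c(\mathcal E^*))}
{\det(1-tF\mid H^2_c(\mathcal E^*))}.
\end{equation}
By Poincar\'e duality (\cite{Kedlaya2} in the $p$-adic case),
$H^2_c(\mathcal E^*)=H^0(\mathcal E)^*(-1)$.

Fix an embedding of the algebraic closure of the coefficient field into
$\C$. The space $H^0(\mathcal E)$ embeds into the fibre at $s_v$, hence the
eigenvalues of $F$ on $H^2_c(\mathcal E^*)$ have absolute value $q$. The
eigenvalues on $H^1_c(\mathcal E^*)$ have absolute value at most $q^{1/2}$,
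by \cite[II, 3.3.4]{DeligneW} and \cite[Theorem 5.3.2]{Kedlaya3}. Therefore
the fraction \eqref{_L_Equation_} is reduced.

A series in $\Q[[t]]$ which is rational over an extension of $\Q$ is
rational over $\Q$, with the same reduced denominator. We conclude that the
polynomial
\[
\det\big(1-qtF^{-1}\mid H^0(\mathcal E)\big)
\]
belongs to $\Q[t]$, and is the same for $\mathcal E_\ell$ and
$\mathcal E_p$. By \eqref{_specialization_Equation_}, the Frobenius has the
same rational characteristic polynomial on $I_\ell$ and on
$H^0_\rig(C_v,\mathcal E_p)$. In particular,
\begin{equation}\label{_dim_Equation_}
\dim_{k_v}H^0_\rig(C_v,\mathcal E_p)=\dim_\Q I.
\end{equation}

\step{4}
It remains to identify $H^0_\rig(C_v,\mathcal E_p)$ with $D_\cris(I_p)$.
Consider the morphism $Y_v\to\overline Y_v\times C_v$ of smooth projective
schemes over $C_v$. Pullback along it, followed by the K\"unneth projection,
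gives a morphism of convergent $F$-isocrystals
\[
H^{2m}_\cris(\overline Y_v)[1/p](m)\otimes\mathcal O
\longrightarrow\mathcal E_p
\]
with constant source. Its fibre at $s_v$ is $\rho_\cris$. (The relative
K\"unneth map is an isomorphism because it is an isomorphism on each fibre.)
The restriction from overconvergent to convergent $F$-isocrystals is fully
faithful (\cite{Kedlaya1}), so this morphism is overconvergent. Passing to
horizontal sections, we see that $\rho_\cris$ factors through the Frobenius
equivariant injection
\[
H^0_\rig(C_v,\mathcal E_p)\hookrightarrow(\mathcal E_p)_{s_v}.
\]
By \eqref{_Fontaine_Equation_}, the image of this injection contains
$D_\cris(I_p)$. By \eqref{_dim_Equation_}, the two spaces have the same
dimension, hence they are equal.
\done

\section{Families with full monodromy}
\label{_families_Section_}

The hypothesis of Theorem \ref{_main_Theorem_} can often be checked without
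computing the monodromy group. Recall that a mixed Hodge structure is of
{\bf Hodge--Tate type} if its Hodge numbers $h^{p,q}$ vanish for $p\neq q$.

\begin{corollary}\label{_degeneration_Corollary_}
Let $f:X\to S$ be a family. Assume that the limit mixed Hodge structure of
$R^if_*\Q$ along some holomorphic map from a punctured disc to $S(\C)$ is of
Hodge--Tate type. Then $R^if_*\Q$ has full monodromy. In particular, the
Mumford--Tate conjecture holds in degree $i$ for the very general fibre, for
all $\ell$.
\end{corollary}

\pf
Passing to finite covers of $S$ and of the punctured disc, we may assume that
the monodromy is connected and the local monodromy is unipotent. The limit
mixed Hodge structure (\cite{Schmid}) is functorial, and commutes with tensor
products and duals. Let $I$ be the fixed part of a tensor construction of
weight $0$. By (a), it is a constant subvariation, so it is equal to its own
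limit. Thus $I$ is a pure substructure of weight $0$ in a mixed Hodge
structure of Hodge--Tate type, and has type $(0,0)$. Now apply Claim
\ref{_full_Claim_} and Theorem \ref{_main_Theorem_}.
\done

Next we consider {\bf Calabi--Yau fourfolds}, by which we mean connected
smooth projective fourfolds with trivial canonical bundle. For a family of
such fourfolds, denote by $\theta_u:H^{p,q}\to H^{p-1,q+1}$ the derivative of
the period map along a tangent vector $u$. {\bf The Yukawa coupling} is the
quartic map $u\mapsto\theta_u^4|_{H^{4,0}}$.

\begin{theorem}\label{_CY_Theorem_}
Let $f:X\to S$ be a family of Calabi--Yau fourfolds. Assume that at some point
the Kodaira--Spencer map $T_sS\to H^1(X_s,T_{X_s})$ is surjective and non-zero.
Let $s$ be very general, and $\ell$ any prime. Then
\begin{description}
\item[(i)] The space of Tate classes in $H^4(X_s,\Q_\ell(2))$ is the
$\Q_\ell$-span of the Hodge classes. In particular, the Hodge classes of
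codimension $2$ on $X_s$ are algebraic if and only if the Tate classes of
codimension $2$ are $\Q_\ell$-linear combinations of algebraic classes.
\item[(ii)] If the Yukawa coupling does not vanish identically, the
Mumford--Tate conjecture holds for $H^4(X_s)$.
\end{description}
\end{theorem}

\pfstep
Put $H=R^4f_*\Q(2)$, keeping the notation $H^{p,q}$, $p+q=4$, for its Hodge
components. Assume that the monodromy is connected. Contraction with the
holomorphic volume form identifies $H^1(X_s,T_{X_s})$ with $H^{3,1}$.
Therefore, on a dense Zariski open subset of $S$,
\begin{equation}\label{_KS_Equation_}
H^{3,1}=\sum_u\theta_u(H^{4,0})\neq0.
\end{equation}
Using a polarization, write $H=I\oplus I^\bot$, where $I$ is the fixed part.
The line $H^{4,0}$ lies in one of the summands. Since $\theta$ vanishes on
$I$, \eqref{_KS_Equation_} shows that it lies in $I^\bot$, and then
$H^{3,1}$ lies in $I^\bot$ as well. Thus $I$ consists of Hodge classes. By
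Theorem \ref{_fixed_Theorem_}, $I_\ell$ consists of Tate classes.

Conversely, at a very general point both $\MT_s$ and $G_{\ell,s}$ contain the
monodromy group. Hence all Hodge classes lie in $I$, and all Tate classes lie
in $I_\ell$. Algebraic cycles over $\C$ and over $\overline{k(s)}$ span the
same $\Q$-subspace of $I$. This proves (i).

\step{2}
Choose a Hodge generic point $s$ where \eqref{_KS_Equation_} holds and the
Yukawa coupling is non-zero. By (b) and (c), the reductive Lie algebra of
$\MT_s$ is a direct sum of ideals $\mathfrak m\oplus\mathfrak c$, where
$\mathfrak m$ is the Lie algebra of $M_s$. Let $h$ be the operator acting as
$p-2$ on $H^{p,4-p}$, and write $h=h_1+h_2$, with $h_1\in\mathfrak m_\C$ and
$h_2\in\mathfrak c_\C$. It suffices to show that $h_2=0$. Indeed, then
$\MT_s=M_s$, so $H$ has full monodromy. The same is true for $R^4f_*\Q$ by
Claim \ref{_full_Claim_}, and Theorem \ref{_main_Theorem_} applies.

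The operator $h_2$ commutes with $M_s$ and with $h$. By (a), it extends to a
flat endomorphism preserving the Hodge decomposition at every point.
Therefore it commutes with $\theta$. Since $h_2$ is skew with respect to the
polarization, it acts on the lines $H^{4,0}$ and $H^{0,4}$ by opposite
scalars. These scalars are equal, because $\theta_u^4\neq0$ for some $u$.
Thus $h_2$ vanishes on both lines. It vanishes on $H^{3,1}$ by
\eqref{_KS_Equation_}, and on $H^{1,3}$ by duality. This gives $h_2h=0$.

The functional $x\mapsto\Tr(h_2x)$ vanishes on
$[\mathfrak m,\mathfrak m]=\mathfrak m$. Therefore
\[
\Tr(h_2^2)=\Tr(h_2h)-\Tr(h_2h_1)=0.
\]
The adjoint action of $h_1$ on $\mathfrak m_\C$ coincides with that of $h$,
so it is semisimple with integer eigenvalues. Hence $h_1$ is semisimple with
rational eigenvalues in every representation. Since $h_1$ commutes with $h$,
the operator $h_2=h-h_1$ is also semisimple with rational eigenvalues. Then
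$\Tr(h_2^2)=0$ implies $h_2=0$.
\done

The last application concerns all fibres, including those which are not Hodge
generic.

\begin{corollary}\label{_transfer_Corollary_}
Let $H$ and $H''$ be geometric systems, and $H'=H\oplus H''$. Assume that $H$
has full monodromy, and that the projection $\MT(H'_s)\to\MT(H_s)$ has finite
kernel at the Hodge generic points of $H'$. Then, for every $s\in S(\C)$ and
every $\ell$, each of the following statements holds for $H'$ if and only if
it holds for $H$:
\[
G_{\ell,s}\text{ is reductive};\qquad
G_{\ell,s}\subset(\MT_s)_{\Q_\ell};\qquad
G_{\ell,s}=(\MT_s)_{\Q_\ell}.
\]
\end{corollary}

\pf
Let $G$ and $G'$ be the groups $w(\Gm)\cdot M_s$ for $H$ and $H'$. At a Hodge
generic point, $G'\subset\MT(H'_s)$ surjects onto $G=\MT(H_s)$. Comparing
dimensions, we obtain $G'=\MT(H'_s)$. Thus $H'$ has full monodromy, and
$G'\to G$ is an isogeny. By parallel transport, it is an isogeny at every
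point.

By Claim \ref{_full_Claim_} and Theorem \ref{_main_Theorem_} (i), the
Mumford--Tate group and the $\ell$-adic group of $H'_s$ are connected
subgroups of $G'_{\Q_\ell}$. They surject onto the corresponding groups of
$H_s$. An isogeny induces a bijection between connected subgroups, which
preserves inclusions and reductivity.
\done

\begin{remark}
When $H$ is the first cohomology of an abelian scheme, the first two
statements hold for $H$ by \cite{FW} and \cite{DeligneAH}. Therefore they hold
for all fibres of $H'$.
\end{remark}

\begin{remark}
Consider a polarized family of hyperk\"ahler varieties with $b_2\geq4$ and
dominant period map. Its second cohomology $H$ has full monodromy
(\cite{Andre2}), and its total cohomology $H'$ satisfies the assumption on the
kernel (see \cite{TZ}). Corollary \ref{_transfer_Corollary_} reduces the
Mumford--Tate conjecture in all degrees to Andr\'e's theorem in degree two.
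This recovers the case $b_2\geq4$ of the theorem of Tang--Zou and Ito--Zou.
\end{remark}

\section{What remains open}

We have proved the Mumford--Tate conjecture for very general fibres when the
monodromy is full, and for the derived groups when all flat endomorphisms on
finite covers are Hodge. In the second case we do not compare the centres.
This would require separating the Hodge classes from the other invariant
tensors, whereas Lemma \ref{_compatible_Lemma_} sees only the fixed part as a
whole. For the same reason, Theorem \ref{_fixed_Theorem_} says nothing about
an individual Hodge class in a fixed part with several Hodge types. Finally,
we do not prove that the classes in Theorem \ref{_fixed_Theorem_} are absolute
Hodge.

{\small
\begin{thebibliography}{SGA1}

\bibitem[A1]{Andre1} Y. Andr\'e, {\em Mumford--Tate groups of mixed Hodge
structures and the theorem of the fixed part}, Compositio Math. 82 (1992).

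\bibitem[A2]{Andre2} Y. Andr\'e, {\em On the Shafarevich and Tate conjectures
for hyperk\"ahler varieties}, Math. Ann. 305 (1996).

\bibitem[BBU]{BBU} G. Baldi, G. Binyamini, D. Urbanik, {\em Algebraic Hodge
generic points are dense}, arXiv:2606.08882.

\bibitem[DA]{DAddezio} M. D'Addezio, {\em The monodromy groups of lisse sheaves
and overconvergent $F$-isocrystals}, Selecta Math. 26 (2020).

\bibitem[D1]{DeligneH} P. Deligne, {\em Th\'eorie de Hodge II},
Publ. Math. IH\'ES 40 (1971).

\bibitem[D2]{DeligneW} P. Deligne, {\em La conjecture de Weil I, II},
Publ. Math. IH\'ES 43 (1974), 52 (1980).

\bibitem[D3]{DeligneAH} P. Deligne, {\em Hodge cycles on abelian varieties},
in: Lecture Notes in Math. 900, Springer, 1982.

\bibitem[ELS]{ELS} J.-Y. \'Etesse, B. Le Stum, {\em Fonctions $L$ associ\'ees
aux $F$-isocristaux surconvergents I}, Math. Ann. 296 (1993).

\bibitem[F1]{FaltingsA} G. Faltings, {\em Arakelov's theorem for abelian
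varieties}, Invent. Math. 73 (1983).

\bibitem[F2]{FaltingsC} G. Faltings, {\em Crystalline cohomology and $p$-adic
Galois representations}, in: Algebraic analysis, geometry, and number theory,
Johns Hopkins Univ. Press, 1989.

\bibitem[FW]{FW} G. Faltings, G. W\"ustholz et al., {\em Rational points},
Vieweg, 1984.

\bibitem[IZ]{IZ} K. Ito, H. Zou, {\em Semisimplicity, purity and Mumford--Tate
conjecture for hyper-K\"ahler varieties}, arXiv:2610.07890.

\bibitem[KM]{KM} N. Katz, W. Messing, {\em Some consequences of the Riemann
hypothesis for varieties over finite fields}, Invent. Math. 23 (1974).

\bibitem[Ke1]{Kedlaya1} K. Kedlaya, {\em Full faithfulness for overconvergent
$F$-isocrystals}, in: Geometric aspects of Dwork theory, de Gruyter, 2004.

\bibitem[Ke2]{Kedlaya2} K. Kedlaya, {\em Finiteness of rigid cohomology with
coefficients}, Duke Math. J. 134 (2006).

\bibitem[Ke3]{Kedlaya3} K. Kedlaya, {\em Fourier transforms and $p$-adic
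``Weil II''}, Compositio Math. 142 (2006).

\bibitem[KW]{KW} M. Kisin, S. Wortmann, {\em A note on Artin motives},
Math. Res. Lett. 10 (2003).

\bibitem[Kr]{Kreutz} T. Kreutz, {\em $\ell$-Galois special subvarieties and the
Mumford--Tate conjecture}, arXiv:2111.01126.

\bibitem[L]{Lazda} C. Lazda, {\em Incarnations of Berthelot's conjecture},
J. Number Theory 166 (2016).

\bibitem[MaT]{MatsudaTrihan} S. Matsuda, F. Trihan, {\em Image directe
sup\'erieure et unipotence}, J. Reine Angew. Math. 569 (2004).

\bibitem[Mo1]{Moonen1} B. Moonen, {\em On the Tate and Mumford--Tate conjectures
in codimension 1 for varieties with $h^{2,0}=1$}, Duke Math. J. 166 (2017).

\bibitem[Mo2]{Moonen2} B. Moonen, {\em Families of motives and the
Mumford--Tate conjecture}, Milan J. Math. 85 (2017).

\bibitem[O]{Ogus} A. Ogus, {\em $F$-isocrystals and de Rham cohomology II.
Convergent isocrystals}, Duke Math. J. 51 (1984).

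\bibitem[Sch]{Schmid} W. Schmid, {\em Variation of Hodge structure: the
singularities of the period mapping}, Invent. Math. 22 (1973).

\bibitem[Se]{Sen} S. Sen, {\em Lie algebras of Galois groups arising from
Hodge--Tate modules}, Ann. of Math. 97 (1973).

\bibitem[SGA1]{SGA1} A. Grothendieck, {\em Rev\^etements \'etales et groupe
fondamental}, Lecture Notes in Math. 224, Springer, 1971.

\bibitem[TZ]{TZ} Z. Tang, H. Zou, {\em Monodromy rank and the semisimple
Mumford--Tate conjecture for hyper-K\"ahler varieties}, arXiv:2602.19835.

\bibitem[Ts]{Tsuji} T. Tsuji, {\em $p$-adic \'etale cohomology and crystalline
cohomology in the semi-stable reduction case}, Invent. Math. 137 (1999).

\end{thebibliography}}

\end{document}
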